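\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{const}[thm]{Construction}
\newtheorem{prob}[thm]{Problem}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Infinite cubes dual to convex walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group $G$ acting properly and cocompactly on a $\CAT(0)$ $2$--complex with a locally finite invariant system of convex walls, infinitely many of which cross pairwise. The dual cube complex is infinite dimensional, and this answers a question of Hruska and Wise.

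No other choice of walls does better. Although $G$ has unbounded orbits on the dual, it fixes a point in every $\CAT(0)$ cube complex that is finite dimensional or locally finite. The main step is to find a convex free subgroup of a two-dimensional $\CAT(0)$ group that does not have bounded packing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sageev's construction turns a system of walls into an action on a $\CAT(0)$ cube complex \cite{Sageev95}. How much the action says about the group depends on the finiteness properties of this complex. The most basic of these is its dimension, which is the supremum of the sizes of pairwise crossing families of walls.

The main finiteness theorems all begin with a convexity hypothesis. Sageev proved that quasiconvex walls in a hyperbolic group have a cocompact dual \cite{Sageev97}, and Hruska--Wise extended this to relatively hyperbolic groups \cite{HW14}. In the presence of flats cocompactness can fail. Even so, Niblo--Reeves showed that the convex walls in the Davis complex of a finitely generated Coxeter group have a finite dimensional, locally finite dual \cite{NR03}. This suggests that convexity in a $\CAT(0)$ space might always control the dimension. Guralnik took up the finiteness questions in this generality \cite{Guralnik}. Hruska--Wise asked whether a locally finite invariant system of convex walls in a $\CAT(0)$ space with a proper cocompact action can have an infinite dimensional dual \cite[Problem~4.2]{HW14}.

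\subsection{The goal of this paper}

We show that it can, and that the obstruction may lie in the group itself. A \emph{convex wall} in $X$ is a closed convex subspace whose complement has exactly two components. An \emph{infinite cube} in a $\CAT(0)$ cube complex is an infinite set of edges at one vertex, any two of which span a square. A complex that is finite dimensional or locally finite has no infinite cube.

\begin{thm}[Convex walls with infinite cubes]\label{thm:main}
There is a group $G$ acting properly and cocompactly on a piecewise Euclidean $\CAT(0)$ $2$--complex $X$, and a locally finite $G$--orbit $\W$ of convex walls in $X$, with the following properties.
\begin{enumerate}
\item Infinitely many walls of $\W$ cross pairwise. In particular the dual cube complex $C(X,\W)$ is infinite dimensional.
\item $G$ has unbounded orbits on $C(X,\W)$.
\item Every action of $G$ on a $\CAT(0)$ cube complex with no infinite cube has a global fixed point.
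\end{enumerate}
\end{thm}

The walls are as simple as one could ask. Each is a tree, it is the fixed set of a reflection, and it has two convex open halfspaces. The walls in (1) meet pairwise at angle $\pi/3$.

A subgroup $H$ of a finitely generated group has \emph{bounded packing} if, for each $D$, there is a bound on the number of distinct left cosets of $H$ that are pairwise within distance $D$ \cite{HW09}. This property underlies the finite dimensionality results of \cite{Sageev97,HW14}. The following consequence of Theorem~\ref{thm:clique} is the heart of the paper.

\begin{thm}[Convex subgroups without bounded packing]\label{thm:packing}
There is a finite nonpositively curved $2$--complex $Z$ and a free subgroup $H\le\pi_1Z$, acting cocompactly on a convex tree in $\widetilde Z$, such that infinitely many left cosets of $H$ are pairwise within a fixed distance.
\end{thm}

\subsection{Why does convexity not suffice?}

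Convex walls that cross pairwise, but do not all pass near one point, bound large triangles. In Euclidean space two walls of a large periodic family must be parallel. In a space that branches, the triangles can lie in different sheets, and we arrange that they do.

We start with a sheared grid in a product of two trees, in which a vertical ray $a_i$ crosses a diagonal segment $b_j$ whenever $i<j$. The $j$-th tree will pass through the common endpoint of $a_j$ and $b_j$. It runs at angle $\pi/6$ to each of them, in two sheets attached along the grid lines. A further sheet at the point $a_i\cap b_j$ carries a branch of the $i$-th tree and a branch of the $j$-th tree until they meet.

The difficulty is to do this with a \emph{finite} quotient complex. If the sheets were periodic, their periodic continuations would create short cycles in links. We avoid this by ensuring that certain long paths begin with a letter that never occurs in them again, although the paths are nested parallel copies of one another. A square complex that rewrites words makes this possible (Section~\ref{sec:rewrite}). Section~\ref{sec:clique} assembles the sheets. Section~\ref{sec:enlarge} enlarges the complex to gain Property~(T), Section~\ref{sec:walls} turns the trees into mirrors, and Section~\ref{sec:fixed} proves the fixed point theorem.

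\subsection{Survey of related results}

Without convexity, infinite dimensional duals are well known. The closest example is the immersed surface of Rubinstein--Wang in a graph manifold \cite{RW98}, which is distorted \cite{HN19}. Woodhouse determined when the immersed walls of a tubular group have an infinite dimensional dual \cite{Woodhouse}. On the positive side, separable subgroups have bounded packing \cite{Yang}, as do abelian subgroups of cocompactly cubulated groups \cite{WW17}. Guralnik proved that the dual is locally finite when chambers are bounded and the parallel walls property holds \cite{Guralnik}.

Some groups act on a cube complex without a fixed point, yet fix a point in every finite dimensional one. Examples include Thompson's group $V$ and certain torsion groups; see \cite{Genevois} for a discussion, where property (3) above is called $(\mathrm{FW}_\omega)$. These are not $\CAT(0)$ groups, and we know of no earlier $\CAT(0)$ example. Jankiewicz--Wise gave a finitely generated group that acts properly on a locally finite cube complex but on no finite dimensional one \cite{JW}.

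Several of our tools are borrowed. The use of complete square complexes to defeat separability is due to Wise \cite{Wise07}, and their interpretation as automata is due to Glasner--Mozes \cite{GM05}. Our linear rule modulo $3$ is of the kind studied by Bondarenko--D'Angeli--Rodaro \cite{BDR}. Section~\ref{sec:enlarge} is a variant of the Rips constructions in \cite{Wise98,OW07} and of the embeddings in \cite{Bridson98}. Section~\ref{sec:walls} uses Davis's reflection construction \cite{Davis}.

\section{Links and convex graphs}

Our complexes are built from convex Euclidean polygons of finitely many shapes. The link of a vertex is a metric graph whose edge lengths are angles, and we call its vertices \emph{directions}. Points in different components of a link are at infinite distance. A complex is nonpositively curved if every link has girth at least $2\pi$, and its universal cover is then $\CAT(0)$ \cite[II.4.1, II.5.2, II.5.6]{BH}. A subset of a link is \emph{$\pi$--separated} if its points are pairwise at distance at least $\pi$.

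\begin{lem}[Gluing links]\label{lem:glue}
Let $L=L_1\cup L_2$, where the $L_i$ have girth at least $2\pi$ and meet in a finite set $S$ that is $\pi$--separated in both. Then $L$ has girth at least $2\pi$, and an embedded path in $L$ of length less than $\pi$ contains at most one point of $S$. In particular, two points of $L_i$ that are less than $\pi$ apart in $L$ are at the same distance in $L_i$.
\end{lem}

\begin{proof}
An arc in either $L_i$ joining distinct points of $S$ has length at least $\pi$. An embedded cycle lying in neither $L_i$ contains two such arcs.
\end{proof}

\begin{rem}[Complete links]\label{rem:complete}
Let $L$ be a complete bipartite graph with edges of length $\pi/2$, such as a link in a product of two graphs. It has girth at least $2\pi$, and each of its two vertex classes is $\pi$--separated. A point of an edge at distance $\alpha$ from one endpoint is at distance $\pi-\alpha$ from every other vertex in the class of that endpoint. Points on pairwise disjoint edges, all at the same distance from one class, are $\pi$--separated.
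\end{rem}

Let $Z$ be a finite nonpositively curved complex and $Y$ a finite connected graph. A combinatorial map $Y\to Z$ is \emph{locally convex} if the directions at each vertex of $Y$ map injectively to a $\pi$--separated set. Then $H=\pi_1Y$ injects into $\pi_1Z$, and each lift $\widetilde Y\to\widetilde Z$ is an embedding onto a convex tree \cite[II.4.14]{BH}. These lifts, taken up to deck transformations of $\widetilde Y$, are the \emph{elevations} of $Y$. They correspond to the left cosets of $H$.

\begin{defn}[Pinched graphs and cliques]\label{def:pinched}
A \emph{pinched graph} in $Z$ is a locally convex map $Y\to Z$, together with two vertices $y_1,y_2$ having the same image $p$, such that the directions at $y_1$ are at distance at least $\pi/3$ in $\Lk(p)$ from the directions at $y_2$.

An ordered pair of elevations \emph{crosses} at a vertex $z$ if $z$ lies over $y_1$ in the first and over $y_2$ in the second. The two elevations are then distinct. They have no common direction at $z$, so by convexity $z$ is their only common point. A \emph{clique} is an infinite sequence $Y_1,Y_2,\dots$ of elevations such that $(Y_i,Y_j)$ crosses whenever $i<j$.
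\end{defn}

Choose a base vertex $y_0$ of $Y$. Let $g\in\pi_1Z$ be represented by a path in $Y$ from $y_0$ to $y_1$ followed by a path in $Y$ from $y_2$ to $y_0$. Then the cosets $k_1H,k_2H,\dots$ form a clique exactly when
\begin{equation}\label{eq:clique}
k_i^{-1}k_j\in HgH\qquad\text{for all } i<j .
\end{equation}

\section{A square complex that rewrites words}\label{sec:rewrite}

\subsection{The complex}

Let $\A$ be the alphabet with the following four classes of letters:
\[
\{r_u\}_{u\in\F_3^2},\qquad \{c_t\}_{t\in\F_3},\qquad \{e_t\}_{t\in\F_3^2},\qquad \{x,x^*\}.
\]
We call them \emph{states}, \emph{cleaners}, \emph{erasers} and \emph{switches}. The state $m=r_{(1,0)}$ is the \emph{marker}. Define a map $(a,b)\mapsto(a',b')$ of $\A^2$ by
\begin{align*}
(r_{(u,0)},c_t)&\mapsto(r_{(u+t,0)},c_{t-u}), & (m,x)&\mapsto(m,x^*),\\
(r_u,e_t)&\mapsto(r_{u+t},e_{t-u}), & (m,x^*)&\mapsto(m,x),
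\end{align*}
and let it fix all other pairs. Each letter stays in its class, and every pair $(s,s)$ is fixed. Since $2$ is invertible in $\F_3$, each of the pairs $(a,b')$, $(a',b)$ and $(a',b')$ determines $(a,b)$.

\begin{const}
Let $\Omega$ have one vertex, loops $h_s,v_s$ for $s\in\A$, and a rectangle
\[
v_a\,h_b=h_{b'}\,v_{a'}
\]
for each $(a,b)\in\A^2$. Its link is complete bipartite, by the last observation. Subdivide the rectangle $v_sh_s=h_sv_s$ along its diagonal $d_s=h_sv_s$.
\end{const}

For a word $w=s_1\cdots s_n$ write $d_w=d_{s_1}\cdots d_{s_n}$, and similarly $h_w$ and $v_w$. Pushing each $h$ to the left gives
\begin{equation}\label{eq:triangle}
d_w=h_{w^h}\,v_{w^v}
\end{equation}
for words $w^h,w^v$ of length $n$. They are computed recursively. To append a letter $s$ to $w$, push $s$ through $w^v$ from right to left using the rule above. Append the letter that emerges to $w^h$, and append $s$ to the rewritten $w^v$. The pushed letter meets the most recent letters first, so
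\begin{equation}\label{eq:suffix}
w^v\text{ is a suffix of }(w_0w)^v\text{ for all words }w_0,w .
\end{equation}

\begin{lem}[Control]\label{lem:control}
Let $w$ be a word. By appending a suitable word of erasers to $w$, the states occurring in $w^v$ can be changed to any prescribed states. By appending a suitable word of cleaners, the states of the form $r_{(u,0)}$ in $w^v$ can be changed to any prescribed states of that form. In neither case is any other letter of $w^v$ changed.
\end{lem}

\begin{proof}
Erasers act on the two coordinates separately by the rule for cleaners, so we treat cleaners. Let $u_1,\dots,u_k\in\F_3$ be the values of the relevant states, numbered from the right. Appending $c_t$ creates no new state and replaces $u_i$ by $u_i+t-\sum_{l<i}u_l$. Put $U=\sum u_iz^{i-1}$ in the ring $\F_3[z]/(z^k)$. Then
\[
U\longmapsto AU+\frac{t}{1-z},\qquad\text{where}\quad A=1-\frac{z}{1-z}.
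\]
Appending $c_{t_1}\cdots c_{t_k}$ therefore gives $A^kU+(1-z)^{-1}\sum t_lA^{k-l}$. Since $A-1$ is $z$ times a unit, the elements $1,A,\dots,A^{k-1}$ form a basis of the ring. So every value is attained.
\end{proof}

\subsection{An infinite word}

We use Lemma~\ref{lem:control} twice. First define
\[
\beta_1=m,\qquad \beta_{j+1}=\beta_j\,x\,\kappa_j\,m ,
\]
where $\kappa_j$ is a word of cleaners such that every state in $(\beta_jx\kappa_j)^v$ is $r_{(0,0)}$. This is possible because, inductively, every state in $(\beta_jx)^v$ has second coordinate zero. Thus $\beta_j$ contains $j$ markers, while $\beta_j^v$ contains only one, its last letter. Next define
\[
\omega=\beta_1\,x\,\varepsilon_1\ \beta_2\,x\,\varepsilon_2\ \beta_3\,x\,\varepsilon_3\cdots,
\]
where $\varepsilon_j$ is a word of erasers such that every state in $(\beta_1x\varepsilon_1\cdots\beta_jx\varepsilon_j)^v$ is $r_{(0,1)}$.

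A \emph{mark} is a position in $\omega$ immediately after a marker. The switches in $\omega$ all equal $x$, and they are exactly the letters that follow marks. Let $\omega[P,Q]$ denote the subword between positions $P$ and $Q$.

\begin{prop}[Letters that do not recur]\label{prop:word}
Let $P<Q$ be marks and let $w=\omega[P,Q]$. Then $w^v$ ends with $m$ and contains no other $m$, and $w^h$ begins with $x$ and contains no other $x$.
\end{prop}

\begin{proof}
Suppose $Q$ follows the $i$-th marker of the block $\beta_j$, so that $\omega[0,Q]=w_0\beta_i$, where $w_0$ ends just before that block. Every state in $w_0^v$ is $r_{(0,1)}$. The word $\beta_i$ contains no erasers, so appending it does not alter $w_0^v$. By \eqref{eq:suffix} we get $\omega[0,Q]^v=w_0^v\beta_i^v$, whose only marker is its last letter. The first assertion follows from \eqref{eq:suffix}.

The first letter of $w^h$ is the first letter of $w$, which is $x$. Any other switch in $w^h$ comes from a letter $x$ following a mark $Q'$ with $P<Q'<Q$. This letter is pushed through $\omega[P,Q']^v$, which contains exactly one marker. So it emerges as $x^*$.
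\end{proof}

\section{An infinite clique of convex trees}\label{sec:clique}

\begin{thm}\label{thm:clique}
There is a finite nonpositively curved $2$--complex $Z$ containing a pinched graph $Y$ that has a clique. All angles of $2$--cells of $Z$ are at least $\pi/6$.
\end{thm}

Theorem~\ref{thm:packing} follows at once. The cosets in a clique are distinct, and by \eqref{eq:clique} they are pairwise within distance $|g|$ in a word metric.

\subsection{The construction}

\begin{const}[The grid and its sheets]
Let $\Lambda$ be a copy of $\Omega$ in which $h_s,v_s,d_s$ have lengths $\frac{\sqrt3}{2},\frac12,1$. Let $\Lambda'$ be a copy whose edges $h'_s,v'_s,d'_s$ have lengths $1,\sqrt3,2$.

Let $\Phi$ be the product of a rose with loops $u_s$ of length $\sqrt3$ and a rose with loops $d_s$ of length $1$, where $s\in\A$. Subdivide the rectangle $u_s\times d_s$ along its diagonal $d'_s=u_sd_s$, which has length $2$. Form the one-vertex complex
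\[
Z_0=\Lambda\cup\Phi\cup\Lambda'
\]
by identifying edges with the same name.
\end{const}

Let $D$ be the graph with vertices $-,0,+$ and the following edges:
\begin{itemize}
\item a loop $s$ at $-$ for each letter $s\ne m$, and an edge $m$ from $-$ to $0$;
\item an edge $x$ from $0$ to $+$, and a loop $s$ at $+$ for each letter $s\ne x$.
\end{itemize}
The first list spans the \emph{left half} of $D$, and the second its \emph{right half}. There are two maps of $D$ to $Z_0$ that concern us:
\[
\begin{array}{c|cc}
 & \text{left half} & \text{right half}\\ \hline
E\colon D\to Z_0 & s\mapsto v_s & s\mapsto h'_s\\
Y_0\colon D\to Z_0 & s\mapsto v'_s & s\mapsto h_s
\end{array}
\]

\begin{const}[The crossing sheet]
Let $R$ be a copy of the right half of $D$, with vertices $0,+$ and edges $\bar e$ of length $\frac{\sqrt3}{2}$. Add to $R$ a loop $\ell_e$ at $+$, of length $\frac{1}{2\sqrt3}$, for every edge $e$ of $D$. Give the edges of $D$ length $\frac12$, and put $\Sigma=D\times R$. After subdividing along diagonals, $\Sigma$ contains three graphs:
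\begin{itemize}
\item $\iota(D)$, where $\iota$ sends an edge $e$ of the left half to $e\times\{0\}$, and an edge $e$ of the right half to the diagonal of $e\times\bar e$;
\item $T_1=\{-\}\times R$;
\item $T_2$, the copy of $D$ formed by the diagonals of the rectangles $e\times\ell_e$.
\end{itemize}
The maps $\iota$ and $E$ assign the same lengths to edges. Form $Z$ from $Z_0\sqcup\Sigma$ by identifying $\iota(e)$ with $E(e)$ for each edge $e$. The three vertices $(-,0)$, $(0,0)$ and $(+,+)$ of $\Sigma$ are thereby identified with the vertex $*$ of $Z_0$.

Form $Y$ from the disjoint union of $Y_0$, $T_1$ and $T_2$ by joining the vertex $+$ of $Y_0$ to the vertex $(-,0)$ of $T_1$, and the vertex $-$ of $Y_0$ to the vertex $(+,+)$ of $T_2$. Let $y_1\in T_1$ and $y_2\in T_2$ be the two copies of the vertex $p=(-,+)$. Let $y_0$ be the vertex $0$ of $Y_0$.
\end{const}

Every $2$--cell of $Z$ is a rectangle or a triangle with angles $\pi/6,\pi/3,\pi/2$. Theorem~\ref{thm:clique} is therefore a consequence of the next three propositions.

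\subsection{The links}

Write $s^+$ and $s^-$ for the initial and terminal ends of a letter $s$. For such a signed letter $\sigma$, let $d(\sigma)$, $h(\sigma)$, and so on, be the corresponding directions at $*$. Remark~\ref{rem:complete} gives the following distances.
\[
\begin{array}{c|c|cc}
\text{link of} & \text{directions} & \sigma=\tau & \sigma\ne\tau\\ \hline
\Lambda & h(\sigma),\,d(\tau) & \pi/6 & 5\pi/6\\
\Lambda & v(\sigma),\,d(\tau) & \pi/3 & 2\pi/3\\
\Phi & d(\sigma),\,d'(\tau) & \pi/3 & 2\pi/3\\
\Lambda' & d'(\sigma),\,h'(\tau) & \pi/3 & 2\pi/3\\
\Lambda' & d'(\sigma),\,v'(\tau) & \pi/6 & 5\pi/6
\end{array}
\]
It also shows that the $d$--directions are $\pi$--separated in the links of $\Lambda$ and $\Phi$, and the $d'$--directions in those of $\Phi$ and $\Lambda'$. By Lemma~\ref{lem:glue}, the link $L_0$ of $Z_0$ has girth at least $2\pi$.

\begin{lem}[Two long angles]\label{lem:angles}
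In $L_0$ we have
\[
\dist\bigl(v(m^-),h'(x^+)\bigr)\ge\frac{4\pi}{3}
\qquad\text{and}\qquad
\dist\bigl(h(x^+),v'(m^-)\bigr)\ge\pi .
\]
\end{lem}

\begin{proof}
An embedded path joining either pair contains an arc in $\Lk\Lambda$ from its first point to some $d(\sigma)$, an arc in $\Lk\Phi$ from a $d$--direction to a $d'$--direction, and an arc in $\Lk\Lambda'$ from some $d'(\tau)$ to its last point. The three arcs have total length at least $\pi$ for the first pair, and at least $2\pi/3$ for the second.

If the path contains two $d$--directions or two $d'$--directions, it has a further arc of length at least $\pi$. Otherwise it consists of the three arcs alone. These cannot all have their minimal length, since that would force $\sigma=\tau$ to equal both $m^-$ and $x^+$. By the table, an arc that is not minimal is longer by at least $\pi/3$.
\end{proof}

\begin{prop}
$Z$ is nonpositively curved.
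\end{prop}

\begin{proof}
At vertices other than $*$ the links are complete bipartite. The link at $*$ is obtained from $L_0$ by attaching the links $N_0,N_-,N_+$ of $\Sigma$ at $(0,0)$, $(-,0)$, $(+,+)$.

The graph $N_0$ is an arc. It is attached at $v(m^-)$ and $h'(x^+)$, which are $\pi/2+\pi/6=2\pi/3$ apart along it. By Lemma~\ref{lem:angles}, the graph $L_1=L_0\cup N_0$ has girth at least $2\pi$. In $L_0$ the direction $h'(x^+)$ is at distance at least $2\pi/3$ from $\Lk\Lambda$, and $v(m^-)$ is at distance at least $2\pi/3$ from $\Lk\Lambda'$. Hence $N_0$ creates no path shorter than $\pi$ between two points of $\Lk\Lambda$, or between two points of $\Lk\Lambda'$.

The graph $N_-$ is a star with arms of length $\pi/2$, attached along its leaves to distinct $v$--directions. The graph $N_+$ is complete bipartite, and is attached along the directions of $\iota(D)$ to distinct $h'$--directions. Both attaching sets are $\pi$--separated on both sides, by Remark~\ref{rem:complete} and the previous paragraph. Now apply Lemma~\ref{lem:glue} twice.
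\end{proof}

\begin{prop}
$Y$ is a pinched graph.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:glue}, attaching $N_\pm$ does not change distances less than $\pi$ in $L_1$. We first consider the three vertices of $Y_0$.

At $0$ the directions are $h(x^+)$ and $v'(m^-)$. They are at least $\pi$ apart in $L_0$ by Lemma~\ref{lem:angles}. Each is at least $\pi/2$ from both attaching points of $N_0$, so they remain at least $\pi$ apart.

At $+$ there are distinct $h$--directions, which are $\pi$--separated, and one direction of $T_1$, namely the center of $N_-$. The center is $\pi/2$ from the attaching points of $N_-$. These are $v$--directions, so they are a further $\pi/2$ from every $h$--direction.

At $-$ there are distinct $v'$--directions and the directions of $T_2$ in $N_+$. Each of these two sets is $\pi$--separated. A direction of $T_2$ lies on an edge of $N_+$ at distance $\pi/6$ from the $D$--end and $\pi/3$ from the $R$--end. For a direction of $\iota(D)$ these distances are $\pi/3$ and $\pi/6$. The two edges have different $R$--ends, one of the form $\ell_e$ and one of the form $\bar e$. So the two directions are at least $\pi/2$ apart. The directions of $\iota(D)$ are attached to $h'$--directions, which are a further $\pi/2$ from every $v'$--direction.

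The remaining vertices of $Y$ map to $p$ and to $(0,+)$, where Remark~\ref{rem:complete} applies directly. Finally, the directions at $y_1$ are the $R$--directions in $\Lk(p)$, and those at $y_2$ are at distance $\pi/3$ from this set.
\end{proof}

\subsection{The clique}

\begin{prop}
$Y$ has a clique.
\end{prop}

\begin{proof}
For $i\le j$, let $P_{ij}$ be the mark of $\omega$ following the $i$-th marker of the block $\beta_j$. Define
\[
k_j=u_{\beta_j}\,d_{\omega[0,P_{jj}]}\in\pi_1(Z,*).
\]
Fix $i<j$, and put $w=\omega[P_{ii},P_{ij}]$ and $z=\omega[P_{ij},P_{jj}]$. Then $\beta_j=\beta_iz$. Every $u_s$ commutes with every $d_t$, and $d'_s=u_sd_s$. Combining this with \eqref{eq:triangle} in $\Lambda$ and in $\Lambda'$, we obtain
\[
k_i^{-1}k_j=d_w\,u_z\,d_z=d_w\,d'_z=h_{w^h}\cdot\bigl(v_{w^v}\,h'_{z^h}\bigr)\cdot v'_{z^v}.
\]
Both $w$ and $z$ run between marks, so Proposition~\ref{prop:word} applies to them. It shows that $h_{w^h}$ is a path in $Y_0$ from $0$ to $+$, and that $v'_{z^v}$ is a path in $Y_0$ from $-$ to $0$. It also shows that the middle factor is $E(\gamma)=\iota(\gamma)$ for a path $\gamma=\gamma_1\gamma_2$ in $D$ from $-$ to $+$, with $\gamma_1$ in the left half and $\gamma_2$ in the right half.

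The projections of $\iota(\gamma)$ to $D$ and $R$ are $\gamma$ and the copy $\bar\gamma_2$ of $\gamma_2$. Let $\ell_\gamma$ be the loop in $R$ obtained from $\gamma$ by replacing each edge $e$ by $\ell_e$. The path $\{-\}\times\bar\gamma_2\ell_\gamma^{-1}$ runs in $T_1$ from $(-,0)$ to $p$. The copy of $\gamma$ in $T_2$ runs from $p$ to $(+,+)$, and has projections $\gamma$ and $\ell_\gamma$. Their concatenation is homotopic to $\iota(\gamma)$, since this holds in each factor of $\Sigma$.

Hence $k_i^{-1}k_j$ is represented by a path in $Y$ from $y_0$ to $y_1$, followed by a path in $Y$ from $y_2$ to $y_0$. This is \eqref{eq:clique}.
\end{proof}

\section{Enlarging the complex}\label{sec:enlarge}

This section is needed only for Theorem~\ref{thm:main}(3). The other conclusions follow by applying Section~\ref{sec:walls} directly to $Z$ and $Y$.

\begin{prop}\label{prop:enlarge}
There is a finite nonpositively curved $2$--complex $Z'$ containing a pinched graph $Y'$ that has a clique, such that $K=\pi_1(Z',p)$ has the following properties.
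\begin{enumerate}
\item $K$ has Property~\textup{(T)}.
\item If $H_1$ and $H_2$ are finite index subgroups of $\pi_1(Y',y_1)$ and $\pi_1(Y',y_2)$, then $K=\langle H_1,H_2\rangle$.
\end{enumerate}
\end{prop}

\subsection{Three ingredients}

Burger--Mozes constructed a simple group acting freely and cocompactly on a product of two locally finite regular trees, preserving the factors \cite{BM00}. Let $\Xi$ be the quotient, made of unit squares, and choose a base vertex. Let $\Xi^v$ and $\Xi^h$ be the components through the base vertex of the vertical and horizontal subgraphs. Fix based loops $\xi$ in $\Xi^v$ and $\zeta$ in $\Xi^h$ that are nontrivial and cyclically reduced.

\begin{lem}\label{lem:BM}
If $A$ and $B$ have finite index in $\pi_1\Xi^v$ and $\pi_1\Xi^h$, then they generate $\pi_1\Xi$.
\end{lem}

\begin{proof}
The group $B$ acts cocompactly on the horizontal tree. The group $A$ acts cocompactly on the vertical tree and fixes a vertex of the horizontal tree. So any point of the product is moved into a fixed bounded set by an element of $B$ followed by an element of $A$. Thus $\langle A,B\rangle$ is cocompact, and has finite index in the infinite simple group $\pi_1\Xi$.
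\end{proof}

The second ingredient is a triangle complex of the familiar difference set type. Let $q\ge5$ be prime, and let $\Pi=\{(t,t^2):t\in\F_q\}$. Let $\Theta$ have vertices $\theta_0,\theta_1,\theta_2$, and edges $A_u\colon\theta_0\to\theta_1$, $B_u\colon\theta_1\to\theta_2$ and $C_u\colon\theta_2\to\theta_0$ for $u\in\F_q^2$. Attach a unit equilateral triangle along $A_uB_{u+\delta}C_{u+2\delta}$ for each $u\in\F_q^2$ and $\delta\in\Pi$.

\begin{lem}\label{lem:Theta}
$\Theta$ is nonpositively curved and $\pi_1\Theta$ has Property~\textup{(T)}. The directions of the $q$ edges $A_{(0,t)}$ are pairwise at least $4\pi/3$ apart, both at $\theta_0$ and at $\theta_1$.
\end{lem}

\begin{proof}
Each link is isomorphic to the bipartite graph on two copies of $\F_q^2$ in which $u$ is joined to $u+\delta$ for $\delta\in\Pi$. At $\theta_0$ the isomorphism scales by $2$. A nonzero vector is a difference of two elements of $\Pi$ in at most one way, and in no way if its first coordinate is zero. Thus the links have no $4$--cycles, and the directions in question have no common neighbors.

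The singular values of convolution by $\Pi$ are the absolute values of the Gauss sums $\sum_t e^{2\pi i(at+bt^2)/q}$. They equal $q$ for $a=b=0$, and $0$ or $\sqrt q$ otherwise. So each link is connected, and the first positive eigenvalue of its normalized Laplacian is $1-q^{-1/2}>\frac12$. A group acting properly and cocompactly on a contractible simplicial $2$--complex with such links has Property~(T), by \.Zuk and Ballmann--\'Swi\k{a}tkowski \cite{Zuk,BS97}. The $\CAT(0)$ complex $\widetilde\Theta$ is simplicial, so this applies.
\end{proof}

\begin{lem}[Discs with nearly straight corners]\label{lem:disc}
For each $\ell$ and all sufficiently large $k$ the following holds. Given $k$ segments with lengths in $[1,\ell]$, there is a nonpositively curved piecewise Euclidean disc having these segments as its consecutive straight sides, with all $k$ corner angles in $[11\pi/12,\pi)$.
\end{lem}

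\begin{proof}
Choose $\rho$ so large that an isosceles triangle with legs $\rho$ and base $\ell$ has apex angle at most $\pi/12$. Erect an isosceles triangle with legs $\rho$ on each segment, and glue these cyclically around a common apex. Each apex angle is at least $1/\rho$, so the cone angle is at least $2\pi$ when $k\ge2\pi\rho$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:enlarge}}

Let $\ell$ be twice the larger of the lengths of $\xi$ and $\zeta$, plus $4$. Fix an odd $k$ as in Lemma~\ref{lem:disc}. Let $q$ be a large prime and put $N=(k+1)q$.

\emph{The complex.} Wedge onto $Z$ at $p$ the complex $\Theta$, based at $\theta_0$, and $2N$ copies $\Xi_1,\dots,\Xi_{2N}$ of $\Xi$. Call the result $Z_1$. Let $Y'$ be obtained from $Y$ by wedging every $\Xi_i^v$ onto $y_1$ and every $\Xi_i^h$ onto $y_2$. For $1\le i\le N$, let $\xi_i$ be the copy of $\xi$ in $\Xi_i$, and let $\zeta_i$ be the copy of $\zeta$ in $\Xi_{N+i}$.

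Form $Z_2$ by adding a new unit edge $f_z$ from $p$ to each vertex $z$ of $Z_1$, including $p$. Then $Z_2$ is nonpositively curved, $Y'$ is a pinched graph in it, and all edges of its links have length at least $\pi/6$. The group $\pi_1(Z_2,p)$ is generated by the set $\Gamma$ consisting of $f_p$ and the loops $f_z\,e\,f_{z'}^{-1}$, where $e$ is an edge of $Z_1$ from $z$ to $z'$. These loops have length at most $4$, and $|\Gamma|=3q^2+O(q)$.

We attach discs of two types along loops $\gamma\,\rho_0\rho_1\cdots\rho_k$.

\begin{enumerate}
\item[(I)] There is one disc for each $\gamma\in\Gamma$, and the $\rho$'s are alternately of the form $\xi_i$ and $\zeta_j$. An Euler circuit of the complete bipartite digraph gives an alternating word of length $2N^2$ with no repeated two-letter subword. For large $q$ we have $2N^2\ge(k+1)|\Gamma|$, and we use disjoint subwords of this word.
\item[(II)] There is one disc for each $\gamma\in\{\xi_1,\zeta_1,\dots,\xi_N,\zeta_N\}$, and the $\rho$'s are alternately of the form $A_{(0,t)}$ and $A_{(0,t')}^{-1}$. An Euler circuit of the complete graph on $\F_q$ gives a sequence of $q(q-1)/2$ indices in which no unordered pair occurs twice consecutively. For large $q$ this number is at least $2N(k+1)$, and we use disjoint segments of this sequence.
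\end{enumerate}

In both cases we take the disc of Lemma~\ref{lem:disc} whose $k$ sides are $\rho_k\gamma\rho_0,\ \rho_1,\dots,\rho_{k-1}$. Each side is a local geodesic of $Z_2$, since the turns at the ends of $\gamma$, and those involving an edge $f_z$, join different components of a link. Let $Z'$ be the resulting complex.

\emph{The links.} The discs add \emph{long} arcs, of length $\pi$, between directions at least $\pi$ apart. They also add \emph{short} arcs, of length at least $11\pi/12$, at their corners. A short arc of type (I) joins a direction at $y_1$ to a direction at $y_2$, lying in different copies of $\Xi$. A short arc of type (II) joins two directions of $\Theta$. In both cases the endpoints were at least $4\pi/3$ apart. By the choice of words, no two short arcs have the same endpoints. Neither do a short arc and a long arc, because a long arc joins two directions of one $\Xi_i$, or joins $\Theta$ to some $\Xi_i$, or has an endpoint on an edge $f_z$.

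An embedded cycle with exactly one new arc therefore has length at least $2\pi$. A cycle with exactly two new arcs either consists of two long arcs, or contains an old edge and has length at least $2\cdot\frac{11\pi}{12}+\frac\pi6=2\pi$. A cycle with more new arcs is longer than $2\pi$. The cone points of the discs have angle at least $2\pi$. So $Z'$ is nonpositively curved.

A path between old directions that uses a new arc, and is shorter than $\pi$, must be a single short arc. No short arc joins two directions at the same vertex of $Y'$, so $Y'$ is still locally convex. The new arcs are longer than $\pi/3$, so $Y'$ is still pinched. Condition \eqref{eq:clique} passes from $\pi_1Z$ to $\pi_1Z'$, so $Y'$ has a clique.

\emph{The group.} By the discs of type (I), the $\xi_i$ and $\zeta_i$ generate $K$. By the discs of type (II), they lie in the image of $\pi_1\Theta$. So $K$ is a quotient of $\pi_1\Theta$, which proves (1). By Lemma~\ref{lem:BM}, the group $\langle H_1,H_2\rangle$ contains the image of every $\pi_1\Xi_i$, and hence every $\xi_i$ and $\zeta_i$. This proves (2). \qed

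\section{The wallspace}\label{sec:walls}

Let $Z'$, $Y'$ and $K$ be as in Proposition~\ref{prop:enlarge}. Let $\{Y_s\}_{s\in S}$ be the elevations of $Y'$. The group $K$ acts transitively on the index set $S$.

\begin{const}[The chamber]
Attach $Y_s\times[0,1]$ to $\widetilde{Z'}$ along $Y_s\times\{0\}$, for each $s\in S$. At each lift $z$ of $p$ exactly one ordered pair $(Y_s,Y_t)$ crosses. There we attach a \emph{kite}, a quadrilateral with angles $2\pi/3,\pi/2,\pi/3,\pi/2$ whose two sides at the obtuse angle have length $1$. These two sides are glued to the edges $\{z\}\times[0,1]$ of $Y_s\times[0,1]$ and $Y_t\times[0,1]$.

The resulting complex $Q$ deformation retracts to $\widetilde{Z'}$, and $K$ acts on it freely and cocompactly. The \emph{mirror} $Q_s$ is the tree consisting of $Y_s\times\{1\}$ and the free sides of kites that meet it.
\end{const}

Put $m_{st}=3$ if $Y_s$ and $Y_t$ cross in one order or the other, and $m_{st}=\infty$ for all other $s\ne t$. By Definition~\ref{def:pinched}, two mirrors meet in exactly one point when $m_{st}=3$, namely the tip of a kite. Otherwise they are disjoint. No point lies in three mirrors.

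\begin{const}[The space and the group]
Let $W$ be the Coxeter group with generating set $S$ and labels $m_{st}$. Let
\[
X=(W\times Q)/\!\sim
\]
where $\sim$ is generated by $(w,y)\sim(ws,y)$ for $y\in Q_s$. The group $K$ permutes $S$ and preserves the labels, so $G=W\rtimes K$ acts on $X$. The complex $X$ is locally finite, $G\backslash X=K\backslash Q$ is compact, and point stabilizers have order at most $6$. So the action is proper and cocompact.
\end{const}

\begin{prop}
$X$ is $\CAT(0)$.
\end{prop}

\begin{proof}
Attach the chambers $wQ$ in order of the word length $|w|$. Distinct chambers of the same length meet only inside shorter ones. The chamber $wQ$ meets the shorter ones in the union of the mirrors $wQ_s$ with $|ws|<|w|$, and these generators $s$ generate a finite group \cite[Sec.~4.7, 8.1]{Davis}. Since all labels are at least $3$, there is either one such $s$, or there are two with label $3$. In both cases the union of mirrors is a tree. As $Q$ is simply connected, so is $X$.

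At a vertex of $\widetilde{Z'}$, each elevation through the vertex adds to the link a star with arms $\pi/2$, attached along a $\pi$--separated set. By Lemma~\ref{lem:glue} this preserves the girth condition and all distances less than $\pi$. At a lift of $p$, the kite then adds an arc of length $2\pi/3$ between the centers of two stars. These centers were at least $\pi/2+\pi/3+\pi/2=4\pi/3$ apart, so the girth remains at least $2\pi$.

At the tip of a kite the link is a circle of length $6\cdot\pi/3$. At any other vertex of a mirror it consists of two poles joined by arcs of length $\pi$, whose midpoints are the directions of the mirror.
\end{proof}

Let $\W$ be the collection of fixed sets $\Fix(r)$, where $r$ ranges over the conjugates in $W$ of elements of $S$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)} and \textup{(2)}]
The set $\Fix(r)$ is closed and convex, being the fixed set of an isometry. It is the union of the mirrors $wQ_s$ with $wsw^{-1}=r$, so it is a tree in the $1$--skeleton. Each edge lies in at most one such tree, so $\W$ is locally finite. It is a single $G$--orbit because $K$ is transitive on $S$.

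By the description of the links, $\Fix(r)$ separates a small ball about each of its points into two pieces, which $r$ interchanges. A connected two-sided subcomplex of a simply connected complex has exactly two complementary components, so $\Fix(r)$ is a convex wall. In each link, a point on one side of the wall is less than $\pi$ from the wall directions and from the other points on that side. Hence a geodesic cannot enter the wall from one side and then run along it or return to that side. So the open halfspaces are convex as well.

A clique provides $s_1,s_2,\ldots\in S$ with $m_{s_is_j}=3$ for all $i\ne j$. The walls $\Fix(s_i)$ and $\Fix(s_j)$ cross at angle $\pi/3$ at the tip of a kite. So $C(X,\W)$ is infinite dimensional \cite[Cor.~3.13]{HW14}.

A reduced word for $w\in W$ gives a path from a point $z\in\widetilde{Z'}$ to $wz$ that crosses $|w|$ distinct walls once each, and meets no others. Since $W$ is infinite, its orbits on $C(X,\W)$ are unbounded.
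\end{proof}

\section{Fixed points}\label{sec:fixed}

Let $G$ act on a $\CAT(0)$ cube complex $C$ with no infinite cube. Cubical subdivision creates no infinite cube, and after subdividing no element of $G$ interchanges the two sides of a hyperplane. A group with Property~(T) stabilizes a cube whenever it acts on a $\CAT(0)$ cube complex, by Niblo--Roller and Gerasimov \cite{NRo98,Gerasimov}. So $K$ fixes a vertex of the subdivision, which we continue to call $C$.

Let $\dist$ denote the metric on the $1$--skeleton, which counts separating hyperplanes. If $o$ is a $K$--fixed vertex, then $n=\dist(o,so)$ does not depend on $s\in S$. Choose $o$ to minimize $n$. If $n=0$ then $G$ fixes $o$, so we suppose that $n>0$ and seek a contradiction.

Let $\mathcal H_s$ be the set of hyperplanes separating $o$ from $so$. Let $\mathcal E_s\subseteq\mathcal H_s$ consist of those that are dual to an edge at $o$. These are nonempty finite sets, and $k\mathcal E_s=\mathcal E_{ks}$ for $k\in K$.

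\begin{lem}[Hexagon lemma]\label{lem:hexagon}
If $m_{st}=3$, then some hyperplane in $\mathcal E_t$ equals or crosses each hyperplane in $\mathcal E_s$.
\end{lem}

\begin{proof}
We first find a vertex $v$ that is separated from $o$ by every hyperplane of $\mathcal H_s$ and by at least one hyperplane of $\mathcal H_t$.

If $\mathcal H_s$ and $\mathcal H_t$ intersect, take $v=so$. Otherwise $\dist(o,sto)=\dist(so,to)=2n$, so $so$ lies on a geodesic from $o$ to $sto$. If some hyperplane of $\mathcal H_t$ separates $o$ from $sto$, take $v=sto$. If none does, then $\dist(o,tsto)=\dist(to,sto)=3n$. Since $tst=sts$, both $so$ and $to$ then lie on geodesics from $o$ to $v=tsto$, and this vertex is as required.

The median of $o$, $to$ and $v$ differs from $o$. The first edge of a geodesic from $o$ to this median is dual to a hyperplane of $\mathcal E_t$ that separates $o$ from $v$. Finally, two distinct hyperplanes that are dual to edges at $o$, and that both separate $o$ from $v$, must cross.
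\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(3)}]
Let $s_1,s_2,\dots$ index a clique. We claim that two of the sets $\mathcal E_{s_i}$ intersect. Suppose they are pairwise disjoint. They all have the same size, so we may number the elements of each by the same finite set. For $i<j$, color the pair $\{i,j\}$ by the number of a hyperplane in $\mathcal E_{s_j}$ that crosses every hyperplane in $\mathcal E_{s_i}$. Such a hyperplane exists by Lemma~\ref{lem:hexagon}. By Ramsey's theorem, there is an infinite set of indices whose pairs all have one color. For these indices, the hyperplanes bearing that number are distinct, cross pairwise, and are dual to edges at $o$. These edges pairwise span squares, so they form an infinite cube. This proves the claim.

Choose $\mathfrak h\in\mathcal E_s\cap\mathcal E_t$, where $(Y_s,Y_t)$ crosses. The stabilizers of $s$ and $t$ in $K$ are simultaneously conjugate to $\pi_1(Y',y_1)$ and $\pi_1(Y',y_2)$. They preserve the finite sets $\mathcal E_s$ and $\mathcal E_t$, so a finite index subgroup of each stabilizes $\mathfrak h$. By Proposition~\ref{prop:enlarge}(2), all of $K$ stabilizes $\mathfrak h$. Hence $K$ fixes the neighbor $o'$ of $o$ across $\mathfrak h$.

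The involution $s$ interchanges $o$ and $so$, so it preserves $\mathcal H_s$. Moreover $s\mathfrak h\ne\mathfrak h$, since $s$ would otherwise interchange the two sides of $\mathfrak h$. The hyperplanes separating $o'$ from $so'$ are therefore those of $\mathcal H_s-\{\mathfrak h,s\mathfrak h\}$. Thus $\dist(o',so')=n-2$, which contradicts the choice of $o$.
\end{proof}

The walls in our example do not fill $X$, since none of them meets $\widetilde{Z'}$. In particular $G$ does not act properly on $C(X,\W)$. Our methods do not settle the following stronger form of the Hruska--Wise question.

\begin{prob}
Let a group act properly and cocompactly on a $\CAT(0)$ space, preserving a locally finite system of convex walls. Suppose that any two sufficiently distant points are separated by a wall. Must the dual cube complex be finite dimensional?
\end{prob}

\end{document}
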